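\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\title{Simple quotients and the Lubotzky-Sarnak Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\HH{{\bf H}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\Alt{{\rm Alt}}
\def\SL{{\rm SL}}
\def\SU{{\rm SU}}
\def\Sp{{\rm Sp}}
\def\PSL{{\rm PSL}}
\def\Isom{{\rm Isom}}
\def\B{{\cal B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\maketitle

\section{Introduction}

We first fix notation for Property $\tau$. If $U$ is a set of vertices of a finite graph $X$, write $\partial U$ for the set of edges joining $U$ to its complement. The {\em Cheeger constant} $h(X)$ is the least value of $|\partial U|/|U|$ over the non-empty sets $U$ containing at most half of the vertices. Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$. A subgroup $\Gamma_0$ of finite index has a Schreier graph $X(\Gamma/\Gamma_0;\Sigma)$. One says that $\Gamma$ has {\em Property $\tau$ with respect to} a family of such subgroups if the Cheeger constants of their Schreier graphs are bounded away from zero. When no family is mentioned, all finite index subgroups are meant. The smaller the family, the stronger the assertion that Property $\tau$ fails. We write $\lambda_1$ for the first positive eigenvalue of the Laplacian of a connected finite graph or closed manifold.

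\begin{conjecture}[Lubotzky-Sarnak]
\label{LS}
No hyperbolic $n$-manifold of finite volume has a fundamental group with Property $\tau$.
\end{conjecture}

Lackenby, Long and Reid \cite{LLR} proved this for a closed orientable hyperbolic 3-manifold $\HH^3/\Gamma$, provided that each geometrically finite subgroup of infinite index lies in a proper finite index subgroup of $\Gamma$. That proviso is now known to hold, by the theorem of Agol \cite{Ag}, which builds on \cite{KM}, \cite{BW} and \cite{Wi}. Agol also showed that $\Gamma$ is large, so the conjecture is settled in dimension 3.

These results say little about the families for which Property $\tau$ fails. The argument of \cite{LLR} controls neither the degrees nor the covering groups. Largeness yields covers that factor through one fixed finite cover, so their degrees are all multiples of a fixed integer. On the other hand, the standard {\em simple} quotients of $\Gamma$, the groups $\PSL_2(\F_p)$ obtained by reducing the holonomy \cite{LR}, do form a family of expanders \cite{SV}.

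Our main result is that Property $\tau$ fails along every family of finite simple groups of unbounded rank. Here the {\em rank} of the alternating group $\Alt(m)$ is $m$, and the rank of a classical group is its Lie rank. Only these two kinds of simple group occur in large rank.

\begin{theorem}
\label{main}
Let $M=\HH^3/\Gamma$ be a hyperbolic 3-manifold of finite volume, and let $\Sigma$ be a finite symmetric generating set of $\Gamma$. There is a constant $C$ such that, for every alternating or classical finite simple group $Q$ of rank $r\geq C$, there is a normal subgroup $\Gamma_Q$ with
$$\Gamma/\Gamma_Q\cong Q\qquad\hbox{and}\qquad h(X(\Gamma/\Gamma_Q;\Sigma))\leq C/r.$$
If $M$ is closed, then also $\lambda_1(\HH^3/\Gamma_Q)\leq C/r^2$.
\end{theorem}

The constant does not depend on the field over which $Q$ is defined. With the same notation, we have the following consequence.

\begin{corollary}
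\label{family}
Let ${\cal Q}$ be any set of finite simple groups of unbounded rank. Then $\Gamma$ does not have Property $\tau$ with respect to its normal subgroups with quotient in ${\cal Q}$. If $M$ is closed, it has regular covers $M_i$ with covering groups in ${\cal Q}$, whose injectivity radii tend to infinity, and for which $\lambda_1(M_i)\rightarrow 0$.
\end{corollary}

The alternating groups show that Property $\tau$ fails in every large degree, and at the fastest possible rate.

\begin{theorem}
\label{sharp}
Let $M$ be a closed hyperbolic 3-manifold. There are constants $c,C>0$ such that, for every integer $m\geq C$, there is a connected $m$-sheeted cover $M_m$ of $M$ with monodromy group $\Alt(m)$ and
$$c/m^2\leq\lambda_1(M_m)\leq C/m^2.$$
In particular there is no cover strictly between $M_m$ and $M$. The lower bound holds for every connected $m$-sheeted cover of $M$.
\end{theorem}

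The proof is not special to dimension 3, and allows torsion. It uses two properties of a lattice $\Gamma<\Isom(\HH^n)$.

\begin{enumerate}
\item[(I)] There is a convex cocompact subgroup $W<\Gamma$ such that $\HH^n/W$ has at least two ends.
\item[(II)] Every product $g_0H_1g_1\cdots H_sg_s$, with $g_i\in\Gamma$ and each $H_i$ a convex cocompact subgroup, is closed in the profinite topology on $\Gamma$.
\end{enumerate}

\begin{theorem}
\label{general}
Let $n\geq2$, and let $\Gamma<\Isom(\HH^n)$ be a lattice satisfying {\rm (I)} and {\rm (II)}. Let $\Sigma$ be a finite symmetric generating set, and $A$ a finite subset of $\Gamma\setminus\{1\}$. There is a constant $C$ with the following property. For every alternating or classical finite simple group $Q$ of rank $r\geq C$, there is an epimorphism $\rho:\Gamma\rightarrow Q$ whose kernel misses $A$, and a subgroup $\Gamma_0\supset\ker\rho$, such that the Schreier graphs $X$ of both $\Gamma_0$ and $\ker\rho$ satisfy
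$$h(X)\leq C/r\qquad\hbox{and}\qquad\lambda_1(X)\leq C/r^2.$$
When $Q=\Alt(m)$, the subgroup $\Gamma_0$ is the preimage of a point stabiliser.
\end{theorem}

Minasyan \cite{Mi} proved that if every quasiconvex subgroup of a word hyperbolic group is closed in the profinite topology, then so is every finite product of such subgroups. So for cocompact $\Gamma$, condition (II) follows from the property called GFERF in \cite{LLR}. Both conditions hold if a cocompact lattice acts properly and cocompactly on a CAT(0) cube complex: it is GFERF by \cite{Ag} and \cite{HW}, and $W$ can be taken to be the stabiliser of one side of an essential hyperplane. This covers the cocompact arithmetic lattices of simplest type in every dimension \cite{BHW}, \cite{BW}. We do not prove Conjecture \ref{LS} itself in dimensions above 3; see \S 4.

The closest earlier results concern the existence of simple quotients. Following Higman and Conder \cite{Co}, Everitt \cite{Ev} showed that every Fuchsian group maps onto all but finitely many alternating groups. Lucchini, Tamburini and Wilson \cite{LTW} showed that the $(2,3,7)$ triangle group maps onto $\SL_d(\F_q)$ for all large $d$ and all $q$. Buran \cite{Bn} constructed alternating quotients of right-angled Coxeter groups. For an arbitrary hyperbolic 3-manifold, we do not know of an earlier proof even of the existence of the quotients in Theorem \ref{main}.

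We borrow from \cite{Co} and \cite{Ev} the idea of joining permutation representations of coprime degrees in a chain, and from \cite{LTW} that of altering a permutation representation by a linear map of bounded support. The joins are made by a form of bending \cite{JM}. What has to be supplied is a source of representations of coprime degrees that can be joined, and a way to identify the image. These are the two propositions of \S 2.

\section{Two preliminary propositions}

Throughout this section $\Gamma$ satisfies (I) and (II).

We start by producing a non-separating hypersurface. Passing to a subgroup of finite index, assume that $W$ is torsion-free. Let $S$ be a boundary component of a smooth neighbourhood of the convex core of $\HH^n/W$. It is closed, connected and two-sided, and each side of it contains an end. Choose half-spaces $D^-,D^+\subset\HH^n$ whose closures embed disjointly in the Kleinian manifold of $W$, on opposite sides of $S$. A high power $g$ of a suitable loxodromic element of $\Gamma$ maps the complement of $D^-$ into $D^+$. Shrink $D^+$ to be this image. Now remove the two half-spaces, and glue their boundaries by $g$. By the Klein-Maskit combination theorem, the result is the Kleinian manifold of $H=\langle W,g\rangle$. It is compact with non-empty boundary. So $H$ is torsion-free and convex cocompact, and its limit set $\Lambda$ is nowhere dense. The hypersurface $S$ is non-separating in $\HH^n/H$.

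Let $K\subset\HH^n$ be a closed metric neighbourhood of the convex hull of $\Lambda$, large enough that $S$ lies in the interior of the compact manifold $K/H$ and does not separate it. The set $K$ is convex, and its translates $gK$, for $g\in\Gamma/H$, form a locally finite family. Hence
$$\B=\{g\in\Gamma: gK\cap K\neq\emptyset\}=H\cup HBH$$
for some finite set $B\subset\Gamma\setminus H$.

\medskip
\noindent{\bf Remark:}~In a connected finite cover of $K/H$, each component of the preimage of $S$ is again non-separating. For if $\sigma$ is a loop crossing $S$ once, then some closed lift of a power of $\sigma$ crosses that component, and always in the same direction. So each such component is crossed exactly once by some loop.

\begin{proposition}
\label{affine}
Let $A$ be a finite subset of $\Gamma\setminus\{1\}$. For some $D\geq1$ there is a homomorphism $g\mapsto\bar g$ from $\Gamma$ onto a group $E$ of affine automorphisms of $\Z^D$ such that:
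\begin{enumerate}
\item[{\rm (a)}] the linear parts of the elements of $E$ form a finite group, and the translations in $E$ have finite index in $\Z^D$;
\item[{\rm (b)}] the image of $H$ is finite;
\item[{\rm (c)}] for every $g\in HBH\cup A$, the linear part of $\bar g$ is non-trivial.
\end{enumerate}
\end{proposition}

\noindent{\bf Proof:}~Put $P=BH\cup A$, so that $1\notin P$. Every element of $HBH$ is conjugate to one of $BH$, so it is enough to prove (c) for $g\in P$.

We claim that there are half-spaces $D_1,D_2\subset\HH^n$ such that
\begin{enumerate}
\item[(i)] no translate of $K$ meets both $D_1$ and $D_2$;
\item[(ii)] $gD_1$ is disjoint from $D_1\cup D_2$ for every $g\in P$.
\end{enumerate}
By the Baire category theorem, there are points $\xi_1,\xi_2$ at infinity which lie in no translate of $\Lambda$, such that $\xi_1$ has trivial stabiliser in $\Gamma$ and $\xi_2\notin\Gamma\xi_1$. Let $D_i$ be a small half-space about $\xi_i$. All geodesics from $D_1$ to $D_2$ meet one compact set. So, by convexity and local finiteness, only finitely many translates of $K$ violate (i). None of these accumulates at $\xi_1$. Next, $\xi_1$ and the points $b^{-1}\xi_i$, for $b\in B$, lie in the domain of discontinuity of $H$. So only finitely many $g\in P$ violate (ii), and each of these has $g\xi_1\notin\{\xi_1,\xi_2\}$. Shrinking $D_1$ and $D_2$ now proves the claim.

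Choose $g_i\in\Gamma$ with $g_iK\subset D_i$. For this, take a high power of a loxodromic element that attracts towards a point at infinity of $D_i$ and repels from a point outside $\Lambda$. Consider the sets
$$HBH,\qquad g_2\B\B g_1^{-1},\qquad g_1\B g_1^{-1}P^{-1},\qquad g_2\B g_1^{-1}P^{-1}.$$
None contains the identity: for the second this is (i), and for the last two it is (ii). All four are closed, by (II). So some torsion-free normal subgroup $\Gamma'$ of finite index misses all of them.

Let $K_g$ be the image of $gK$ in $M'=\HH^n/\Gamma'$. The choice of $\Gamma'$ says exactly the following.
\begin{itemize}
\item Each $K_g$ is an embedded copy of the finite cover $K/(H\cap\Gamma')$ of $K/H$.
\item No $K_g$ meets both $K_{g_1}$ and $K_{g_2}$. In particular these two are disjoint.
\item For $g\in P$, the covering transformation $g$ moves $K_{g_1}$ off $K_{g_1}\cup K_{g_2}$.
\end{itemize}
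Let $S_i\subset K_{g_i}$ be a component of the preimage of $S$, and let $\sigma_i$ be a loop in $K_{g_i}$ crossing $S_i$ once.

Let $r_1(x)=-x$ and $r_2(x)=1-x$ be the generators of the infinite dihedral group, acting on $\Z$. Writing down $r_i$ each time that a loop crosses $S_i$ defines a homomorphism $\phi:\Gamma'\rightarrow\langle r_1,r_2\rangle$. Its image contains a conjugate of $r_1$ and a conjugate of $r_2$, and so contains a non-trivial translation. Since $K_g$ misses one of the $S_i$, the group $\phi(\Gamma'\cap gHg^{-1})$ has order at most 2, for every $g\in\Gamma$.

Now let $\Gamma$ act by right translation on the functions $u:\Gamma\rightarrow\Q$ satisfying $u(\gamma g)=\phi(\gamma)u(g)$ for all $\gamma\in\Gamma'$. A choice of coset representatives identifies this set with $\Q^{[\Gamma:\Gamma']}$. The action is affine, and its linear parts are signed permutation matrices. An element $\gamma\in\Gamma'$ acts on the coordinate $u(g)$ by $\phi(g\gamma g^{-1})$. Therefore $H$ has finite image.

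Let $U$ be the span of the translations in the image of $\Gamma$, and let $\psi$ be the restriction to $U$ of the coordinate $u(1)$. Then $\psi\neq0$, because $\phi(\Gamma')$ contains a non-trivial translation. The finite group of linear parts preserves $U$ and some complement of $U$. Dividing by the complement gives an affine action of $\Gamma$ on $U$; call its image $E$. The vectors $a(0)$, for $a\in E$, generate an $E$-invariant lattice in $U$, which we identify with $\Z^D$. Then (a) and (b) hold.

For $\gamma\in\Gamma'$, let $\chi(\gamma)=\pm1$ record the parity of the number of crossings of $\gamma$ with $S_1\cup S_2$. The linear part of $\bar\gamma$ multiplies $\psi$ by $\chi(\gamma)$. If $g\in P$ had trivial linear part, we would therefore have $\chi(g\gamma g^{-1})=\chi(\gamma)$ for all $\gamma\in\Gamma'$. But $\sigma_1$ crosses $S_1\cup S_2$ once, while its image under $g$ misses $S_1\cup S_2$. This proves (c). \qed

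\medskip
We keep this $E$. The second proposition gives a sufficient condition for a group to be a quotient of $\Gamma$.

\begin{proposition}
\label{onto}
Let $\Sigma$ be a finite generating set of $\Gamma$. There are finite sets $\Phi\subset E\setminus\{1\}$ and $\Theta\subset E$ with the following property.

Let $G$ be a group, $\iota:E\rightarrow G$ a homomorphism, and $L$ a perfect subgroup of $G$ generated by six elements. Write $L_a=\iota(a)L\iota(a)^{-1}$. Suppose that $\iota(E)$ and $L$ generate $G$, and that $L$ commutes with $L_a$ for every $a\in\Phi$. Then there is an epimorphism $\rho:\Gamma\rightarrow G$ such that, for each $s\in\Sigma$,
\begin{equation}
\label{form}
\rho(s)=\Bigl(\prod_{a\in\Theta}\ell_{s,a}\Bigr)\,\iota(\bar s),\qquad\hbox{where }\ell_{s,a}\in L_a.
\end{equation}
\end{proposition}

\noindent{\bf Proof:}~Let $F$ be the free group on $z_1,\dots,z_{18}$. The wreath product $F\wr E$ consists of the pairs $(f,a)$, where $f:E\rightarrow F$ has finite support and $a\in E$. We identify $F$ with the functions supported at $1$, so that $aFa^{-1}$ consists of those supported at $a$. We shall map $\Gamma$ to $F\wr E$, and then discard all but finitely many of the commutation relations.

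\medskip
\noindent{\em A homomorphism to $F\wr E$.} Let $N$ be the kernel of $\Gamma\rightarrow E$, and put $H_0=H\cap N$. An affine map of finite order with trivial linear part is the identity. So (b) and (c) give
\begin{equation}
\label{key}
\hbox{if $g\in\B$ and $\bar g$ is a translation, then $g\in H_0$.}
\end{equation}
Let $S_0$ be a component of the preimage of $S$ in the compact manifold $K/H_0$. Choose a positive side of $S_0$, and let $\widetilde S\subset K$ be its full preimage. For $a\in E$ put
$$S_a=\bigcup_{\bar g=a}g\widetilde S.$$
By (\ref{key}), $S_a$ is a properly embedded, transversely oriented hypersurface in $\HH^n$. Also by (\ref{key}), $S_a$ and $S_{a'}$ are disjoint if $a^{-1}a'$ is a non-trivial translation. We have $gS_a=S_{\bar ga}$, and any compact set meets $S_a$ for only finitely many $a$.

Lift a loop in $K/H_0$ which crosses $S_0$ once, positively. This gives a path $\alpha$ in $K$ from a point $o$ to $to$, where $t\in H_0$. We may assume that $o$ lies on no $S_a$. Let $\Delta$ be the finite set of $a\in E$ for which $\alpha$ meets $S_a$. By (\ref{key}), the only translation in $\Delta$ is the identity, and $\alpha$ crosses the corresponding hypersurface exactly once.

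Let $\tau_i(x)=x+w_i$, for $1\leq i\leq 18$, be distinct translations in $E$, to be specified below. For each $a\in E$ the hypersurfaces $S_{a\tau_i}$ are pairwise disjoint. Given $\gamma\in\Gamma$, follow a path from $o$ to $\gamma o$ transverse to them, and write down $z_i^{\pm1}$ at each crossing of $S_{a\tau_i}$, according to its sign. Since $\HH^n$ is simply connected, the resulting element $f_\gamma(a)\in F$ is independent of the path. Concatenating paths shows that $f_{\gamma\gamma'}(a)=f_\gamma(a)f_{\gamma'}(\bar\gamma^{-1}a)$. Thus $\beta(\gamma)=(f_\gamma,\bar\gamma)$ defines a homomorphism $\beta:\Gamma\rightarrow F\wr E$.

\medskip
\noindent{\em Isolating one coordinate.} Choose $t_i\in\Gamma$ with $\bar t_i=\tau_i$, and let ${\cal S}$ be the union of the $S_{\tau_i}$. The path $t_i\alpha$ crosses ${\cal S}$ exactly once, and its endpoints lie in one $N$-orbit. As $S_0$ is connected, every component of ${\cal S}$ is crossed by an $N$-translate of one of these paths. So adjacent components of $\HH^n\setminus{\cal S}$ are equivalent under $N$, and hence all components are. After multiplying $t_i$ by an element of $N$, we may therefore assume that $f_{t_i}(1)=1$.

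Put $\gamma_i=t_i\,t\,t_i^{-1}\in N$. Then
$$f_{\gamma_i}(a)=f_{t_i}(a)\,f_t(\tau_i^{-1}a)\,f_{t_i}(a)^{-1}.$$
It follows that $f_{\gamma_i}(1)=z_i$, and that $f_{\gamma_i}$ is supported in the set $\Delta_i=\bigcup_l\tau_i\Delta\tau_l^{-1}$.

We claim that the $w_i$ can be chosen so that $\Delta_i\cap\Delta_j\cap\Delta_k=\{1\}$ whenever $i,j,k$ are distinct. Suppose that $i\neq j$ and
$$a=\tau_i\delta\tau_l^{-1}=\tau_j\delta'\tau_{l'}^{-1},\qquad\delta,\delta'\in\Delta.$$
Then $\delta$ and $\delta'$ have the same linear part $T$, and
\begin{equation}
\label{overlap}
w_i-w_j-T(w_l-w_{l'})=\delta'(0)-\delta(0).
\end{equation}
The left side, as a linear function of $(w_1,\dots,w_{18})$, vanishes identically in only two cases: when $(l,l',T)=(i,j,1)$, and when $(l,l',T)=(j,i,-1)$. By (a), we can choose $(w_1,\dots,w_{18})$ outside any finite union of proper affine subspaces. We choose it so that (\ref{overlap}) fails in all other cases, and so that no difference $w_j-w_k$ with $j\neq k$ has the form $\delta'(0)-\delta(0)$. In the first case $\delta$ is a translation, so $\delta=1$ and $a=1$. In the second case $a(0)=w_i+w_j+\delta(0)$. If a non-trivial $a$ also lay in $\Delta_k$, then likewise $a(0)=w_i+w_k+\delta''(0)$ for some $\delta''\in\Delta$, which we have excluded. This proves the claim.

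A commutator of two functions is supported in the intersection of their supports. So the following identities hold in $F\wr E$:
\begin{align}
\beta\bigl([[\gamma_i,\gamma_j],\gamma_k]\bigr)&=[[z_i,z_j],z_k]\qquad(i,j,k\hbox{ distinct}),\label{id1}\\
\beta(\gamma_i)\,z_j\,\beta(\gamma_i)^{-1}&=z_iz_jz_i^{-1}.\label{id2}
\end{align}
Let $\Theta$ be the union of the supports of the $f_s$, for $s\in\Sigma$. For each $a\in\Theta$ choose $e_a\in\Gamma$ with $\bar e_a=a$, and put $u_a=f_{e_a}(a)\in F$. Then
\begin{equation}
\label{id3}
\beta(e_a)\,z_j\,\beta(e_a)^{-1}=a\,u_az_ju_a^{-1}\,a^{-1}.
\end{equation}

\medskip
\noindent{\em Finitely many relations.} This step is a standard argument, going back to Baumslag \cite{Ba}. For a finite set $\Phi\subset E\setminus\{1\}$, let $G_\Phi$ be the quotient of $F*E$ by the relations $[F,aFa^{-1}]=1$ for $a\in\Phi$. The group $F\wr E$ is the direct limit of the $G_\Phi$. Order $\Theta$, and send $s\in\Sigma$ to
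$$\Bigl(\prod_{a\in\Theta}a\,f_s(a)\,a^{-1}\Bigr)\bar s\in G_\Phi.$$
As $\Gamma$ is finitely presented, this defines a lift of $\beta$ to $G_\Phi$ once $\Phi$ is large enough. Enlarge $\Phi$ so that the finitely many identities (\ref{id1}), (\ref{id2}) and (\ref{id3}) hold for the lift. This fixes $\Phi$.

Now let $G$, $\iota$ and $L$ be given. Send $z_1,\dots,z_{18}$ to the six generators of $L$, using each three times. Together with $\iota$, this defines a homomorphism $G_\Phi\rightarrow G$. Let $\rho:\Gamma\rightarrow G$ be the composite. It has the form (\ref{form}).

By (\ref{id2}), $\rho(\Gamma)\cap L$ is normal in $L$. By (\ref{id1}) it contains $[[x,y],z]$ for all generators $x,y,z$ of $L$, distinct or not. So it contains $[[L,L],L]$, which equals $L$. By (\ref{id3}), $\rho(\Gamma)$ then contains $L_a$ for every $a\in\Theta$. Finally (\ref{form}) shows that it contains $\iota(\bar s)$ for every $s\in\Sigma$. Hence $\rho$ is onto. \qed

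\section{Proof of Theorem \ref{general}}

Enlarging $\Sigma$ can only increase $h$ and $\lambda_1$, so we may assume that $A\subset\Sigma$. Let $E$, $\Phi$ and $\Theta$ be given by the two propositions. All constants below depend only on these data and on $\Sigma$.

\subsection{}
We first deal with the alternating groups.

For a prime $p$, the group $E$ acts on $\F_p^D$. If $p$ is large, then $E$ induces every translation of $\F_p^D$. Moreover each element of $\Phi$, and each $\bar s$ with $s\in A$, acts non-trivially, and so fixes at most $p^{D-1}$ points.

If $p\equiv1$ mod 4, then $E$ acts by even permutations. Indeed, translations and transvections have odd order, so the sign of an affine map is a character of its determinant. That determinant is $\pm1$, which is a square mod $p$.

Call a subset $J$ of an $E$-set {\em spread} if $aJ\cap J=\emptyset$ for all $a\in\Phi$. For large $p$ there is a spread subset of $\F_p^D$ with $D+20$ points, containing an affine basis. To see this, choose the points one at a time: each has to avoid a bounded number of proper affine subspaces.

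Fix distinct primes $p,p'\equiv1$ mod 4 that are large enough for all of the above. We also require that each $\bar s$ with $s\in A$ moves more than $(D+20)|\Theta|$ points of $\F_p^D$ and of $\F_{p'}^D$.

Since $p^D$ and $(p')^D$ are coprime, every large integer $m$ is the cardinality of an $E$-set
$$Y=Y_1\sqcup\dots\sqcup Y_j,$$
in which each $Y_i$ is a copy of $\F_p^D$ or $\F_{p'}^D$. We say that the points of $Y_i$ have {\em level} $i$. Let $J\subset Y$ be the union of the spread sets just found, one in each $Y_i$. As $E$ preserves levels, $J$ is spread. Choose pairwise disjoint subsets of $J$ as follows:
\begin{itemize}
\item a set $I_0\subset Y_1$ of $D+5$ points, containing an affine basis;
\item for $1\leq i<j$, a set $I_i\subset Y_i\cup Y_{i+1}$ of five points, meeting both $Y_i$ and $Y_{i+1}$;
\item a set $I_*\subset Y_1$ of four points, for use in \S 3.2.
\end{itemize}
Let $L'=\Alt(I_0)$. Let $L''$ be one copy of $\Alt(5)$, acting simultaneously in the standard way on each of $I_1,\dots,I_{j-1}$ and fixing all other points.

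We claim that the conjugates of $L'$ under $\langle E,L''\rangle$ generate $\Alt(Y)$. Recall that if two sets of at least three points intersect, then their alternating groups generate the alternating group of their union. The differences of points of $I_0$ span $Y_1$, so the translates of $L'$ generate $\Alt(Y_1)$. Suppose that we have obtained $\Alt(Z)$, where $Z=Y_1\cup\dots\cup Y_i$ and $i<j$. Some element of $L''$ takes a point $x\in Y_i\cap I_i$ to a point $y\in Y_{i+1}$. If $x',x''\in I_0$ are distinct, it conjugates the 3-cycle $(x\,x'\,x'')$ to $(y\,x'\,x'')$. So we obtain $\Alt(Z\cup\{y\})$. Conjugating by translations, we obtain $\Alt(Z\cup Y_{i+1})$. This proves the claim.

The group $L=L'\times L''$ is perfect, and is generated by four elements. It is supported on the spread set $J$, so it commutes with $L_a$ for $a\in\Phi$. Proposition \ref{onto} gives an epimorphism $\rho:\Gamma\rightarrow\Alt(Y)$ of the form (\ref{form}).

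\subsection{}
Next let $Q$ be a classical group of large rank $r$. Then $Q=G/Z(G)$, where $G$ is one of $\SL(V)$, $\Sp(V)$, $\SU(V)$ and $\Omega(V)$, and $\dim V\geq r$. In characteristic 2 we treat odd-dimensional orthogonal groups as symplectic groups. Thus the form on $V$, if there is one, is non-degenerate. For background on these groups see \cite{Ta}.

Write $V$ as the orthogonal sum of hyperbolic planes and an anisotropic space $V_0$ of dimension at most 2. In the linear case, read ``direct sum'' for ``orthogonal sum'' and ``plane'' for ``hyperbolic plane'', and take $\dim V_0\leq1$. The space $V_0$ may be zero. Over a finite field, the orthogonal sum of four copies of $V_0$ is a sum of hyperbolic planes. Since $p^D\equiv1$ mod 4, we can therefore write $V$ as an orthogonal sum
$$V=\bigoplus_{x\in Y}V_x\ \oplus\ \bigoplus_{y\in Y'}V_y.$$
Here each $V_x$ is a hyperbolic plane, each $V_y$ is a copy of $V_0$, the set $Y'$ is a further copy of $\F_p^D$, and $Y$ is as in \S 3.1, with
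$$m=|Y|=(\dim V-p^D\dim V_0)/2\geq r/2-p^D.$$
Fix isometries identifying summands of the same kind. Then $\Alt(Y)\times\Alt(Y')$ acts on $V$ by permuting the summands. This group is perfect, and so lies in $G$. In particular we get a homomorphism $\iota:E\rightarrow G$, and $L'$ and $L''$ become subgroups of $G$.

Choose $y_0\in Y'$ that is moved by every element of $\Phi$. Let $L'''<G$ be the classical group, of the same kind as $G$, on the subspace
$$\bigoplus_{x\in I_*}V_x\ \oplus\ V_{y_0},$$
acting trivially on the other summands. This subspace has dimension between 8 and 10, so $L'''$ is quasisimple over every finite field. It is generated by two elements, because its simple quotient is \cite{St}. Hence $L=L'\times L''\times L'''$ is perfect and is generated by six elements. It preserves the sum of the summands indexed by the spread set $J\cup\{y_0\}$, and acts trivially on all the others. So it commutes with $L_a$ for $a\in\Phi$.

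It remains to check that $G_1=\langle\iota(E),L\rangle$ is all of $G$. By the claim in \S 3.1, $G_1$ contains $\Alt(Y)\times1$. Also $E$ is transitive on $Y'$. Conjugating $L'''$, we see that $G_1$ contains the classical group on the sum of any four of the $V_x$ and any one of the $V_y$.

Fix $x_0\in Y$, and a hyperbolic basis $e,f$ of $V_{x_0}$. In the linear case, $G_1$ contains the elementary matrices for a basis adapted to the summands, and these generate $G$. In the other cases, the stabilisers of the lines $\langle e\rangle$ and $\langle f\rangle$ are opposite parabolic subgroups, and their unipotent radicals generate $G$. Each radical is an extension of the additive group $V_{x_0}^\perp$ by a group of transvections supported on $V_{x_0}$, the latter being trivial in the orthogonal case. So each radical is generated by elements supported on the sum of $V_{x_0}$ and one other summand. All such elements of the radical lie in $G_1$. Hence $G_1=G$.

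Proposition \ref{onto} now gives an epimorphism $\rho:\Gamma\rightarrow G$ of the form (\ref{form}). We use the same letter for the induced epimorphism onto $Q$.

\subsection{}
We now prove the estimates. In the alternating case put $V_x=x$. In both cases let ${\cal O}$ be the orbit containing the $V_x$, for $x\in Y$. Thus ${\cal O}$ is either $Y$ or a set of planes in $V$, the group $Q$ acts on it transitively, and $|{\cal O}|\geq m$. Let $\Gamma_0$ be the stabiliser in $\Gamma$ of a point of ${\cal O}$. Its Schreier graph $X$ has vertex set ${\cal O}$. Put $b=\max(p,p')^D$.

The group $\iota(E)$ preserves levels. If $x$ has level at least 2, then any element of any $L_a$ takes $V_x$ to some $V_{x'}$, where the levels of $x$ and $x'$ differ by at most 1. So (\ref{form}) gives the following.
\begin{quote}
If $x$ has level greater than $|\Theta|+1$, then each neighbour of $V_x$ in $X$ is some $V_{x'}$, and the levels of $x$ and $x'$ differ by at most $|\Theta|$.
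\end{quote}
For large $m$, choose $i_0$ so that $Z=Y_{i_0}\cup\dots\cup Y_j$ has between $m/4$ and $m/2$ points. Then $i_0\geq m/2b>|\Theta|+1$. Only the lowest $|\Theta|$ levels of $Z$ have neighbours outside $Z$. Therefore
$$h(X)\leq 4b\,|\Sigma|\,|\Theta|/m.$$

The set $Z$ has at least $m/4b$ levels. Divide these into two intervals of nearly equal length. On each interval, take the function of the level that rises with slope 1 to the midpoint and then falls back to zero. Extend both functions by zero to ${\cal O}$. Each has Dirichlet energy $O(m)$, and squared norm at least a constant times $m^3$. Their supports are disjoint, so the min-max principle gives $\lambda_1(X)=O(m^{-2})$.

The Schreier graph of $\ker\rho$ covers $X$. Pulling back $Z$ and the two functions gives the same bounds for it. Since $m\geq r/2-p^D$, these are the required estimates.

Finally let $s\in A$. By the choice of the primes there is a point $x\in Y_j$ such that $\bar sx\neq x$ and $\bar sx\notin\Theta J$. By (\ref{form}), $\rho(s)V_x=V_{\bar sx}\neq V_x$. So $s$ has non-trivial image in $Q$. \qed

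\subsection{}
We can now deduce the results in dimension 3. We use the following comparison, due to Brooks \cite{Br} and Burger \cite{Bu}; see also \cite{Ma}. For a closed Riemannian manifold and a finite generating set of its fundamental group, the ratio of $\lambda_1$ of a connected finite cover to $\lambda_1$ of its Schreier graph lies between two positive constants.

\medskip
\noindent{\bf Proof of Theorem \ref{main}:}~The group $\Gamma$ contains a quasi-Fuchsian closed orientable surface subgroup. This is \cite{KM} when $M$ is closed, and is contained in \cite{KW} otherwise, in each case after passing to an orientable cover. So (I) holds. If $M$ is closed, (II) follows from \cite{Ag} and \cite{Mi}. If not, it follows from the theorem of Minasyan and Mineh \cite{MM} that, in a finitely generated Kleinian group, every finite product of finitely generated subgroups is closed in the profinite topology. Now apply Theorem \ref{general} with $\Gamma_Q=\ker\rho$, and use the comparison above. \qed

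\medskip
\noindent{\bf Proof of Corollary \ref{family}:}~The first assertion is immediate. For the second, let $A_i$ contain one element from each non-trivial conjugacy class of translation length at most $i$. Apply Theorem \ref{general} with $A=A_i$, and with $Q\in{\cal Q}$ of sufficiently large rank. The resulting regular cover has no closed geodesic of length at most $i$, and has $\lambda_1<1/i$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{sharp}:}~Take $Q=\Alt(m)$ and $M_m=\HH^3/\Gamma_0$ in Theorem \ref{general}. This gives the upper bound. There is no intermediate cover, because $\Alt(m)$ is primitive. A connected graph on $m$ vertices has Cheeger constant at least $2/m$. The discrete Cheeger inequality and the comparison above then give the lower bound for every connected $m$-sheeted cover. \qed

\section{Final Comments}

\noindent{\bf 1.}~The statement one would most like is Conjecture \ref{LS} in all dimensions, and we have not proved it. Proposition \ref{affine} shows that a lattice satisfying (I) and (II) has a finite index subgroup mapping onto $\Z$. So Theorem \ref{general} strengthens the conclusion of the conjecture for such lattices, but adds no new case of it. In particular, it says nothing about the trialitarian arithmetic lattices in dimension 7, for which we do not know whether (I) holds.

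\medskip
\noindent{\bf 2.}~The rank in Theorem \ref{main} has to be large. Suppose that $M$ is closed, orientable and not Haken. Then $\Gamma$ has only finitely many conjugacy classes of irreducible representations into $\SL_2(\overline{\F}_2)$, since a curve of characters would give an action on a tree with no fixed point. So only finitely many of the simple groups $\SL_2(\F_{2^k})$ are quotients of $\Gamma$. Note also that the failure of expansion is a feature of the epimorphisms and not of the groups $Q$, which have expanding generating sets of bounded size \cite{KLN}.

\medskip
\noindent{\bf 3.}~Theorem \ref{main} is not a formal consequence of largeness. If $F_2$ is free of rank 2, then $F_2\wr(\Z/2\Z)$ is large, and has no non-abelian simple quotient at all. The geometry enters in Proposition \ref{affine}, where it allows a hypersurface to be embedded in covers of prime power degree.

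\medskip
\noindent{\bf 4.}~Every lattice in $\Isom(\HH^2)$ satisfies (I), with $W$ cyclic. It also satisfies (II), by \cite{Sc} and \cite{Mi}, since it is word hyperbolic and LERF. So Theorem \ref{general} gives another proof of Everitt's theorem, and extends it to all classical groups of large rank.

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. {\bf 18} (2013), 1045--1087.

\bibitem{Ba} G. Baumslag, {\em Wreath products and finitely presented groups}, Math. Z. {\bf 75} (1961), 22--28.

\bibitem{BHW} N. Bergeron, F. Haglund and D. T. Wise, {\em Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. {\bf 83} (2011), 431--448.

\bibitem{BW} N. Bergeron and D. T. Wise, {\em A boundary criterion for cubulation}, Amer. J. Math. {\bf 134} (2012), 843--859.

\bibitem{Br} R. Brooks, {\em The spectral geometry of a tower of coverings}, J. Differential Geom. {\bf 23} (1986), 97--107.

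\bibitem{Bn} M. Buran, {\em Alternating quotients of right-angled Coxeter groups}, Groups Geom. Dyn. {\bf 15} (2021).

\bibitem{Bu} M. Burger, {\em Spectre du Laplacien, graphes et topologie de Fell}, Comment. Math. Helv. {\bf 63} (1988), 226--252.

\bibitem{Co} M. Conder, {\em Generators for alternating and symmetric groups}, J. London Math. Soc. {\bf 22} (1980), 75--86.

\bibitem{Ev} B. Everitt, {\em Alternating quotients of Fuchsian groups}, J. Algebra {\bf 223} (2000), 457--476.

\bibitem{HW} F. Haglund and D. T. Wise, {\em Special cube complexes}, Geom. Funct. Anal. {\bf 17} (2008), 1551--1620.

\bibitem{JM} D. Johnson and J. J. Millson, {\em Deformation spaces associated to compact hyperbolic manifolds}, in Discrete Groups in Geometry and Analysis, Progr. Math. {\bf 67}, Birkh\"auser (1987), 48--106.

\bibitem{KM} J. Kahn and V. Markovic, {\em Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. {\bf 175} (2012), 1127--1190.

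\bibitem{KW} J. Kahn and A. Wright, {\em Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. {\bf 170} (2021), 503--573.

\bibitem{KLN} M. Kassabov, A. Lubotzky and N. Nikolov, {\em Finite simple groups as expanders}, Proc. Natl. Acad. Sci. USA {\bf 103} (2006), 6116--6119.

\bibitem{LLR} M. Lackenby, D. D. Long and A. W. Reid, {\em LERF and the Lubotzky-Sarnak conjecture}, Geom. Topol. {\bf 12} (2008), 2047--2056.

\bibitem{LR} D. D. Long and A. W. Reid, {\em Simple quotients of hyperbolic 3-manifold groups}, Proc. Amer. Math. Soc. {\bf 126} (1998), 877--880.

\bibitem{LTW} A. Lucchini, M. C. Tamburini and J. S. Wilson, {\em Hurwitz groups of large rank}, J. London Math. Soc. {\bf 61} (2000), 81--92.

\bibitem{Ma} T. Mantuano, {\em Discretization of compact Riemannian manifolds applied to the spectrum of Laplacian}, Ann. Global Anal. Geom. {\bf 27} (2005), 33--46.

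\bibitem{Mi} A. Minasyan, {\em Separable subsets of GFERF negatively curved groups}, J. Algebra {\bf 304} (2006), 1090--1100.

\bibitem{MM} A. Minasyan and L. Mineh, {\em Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, arXiv:2207.03362.

\bibitem{SV} A. Salehi Golsefidy and P. P. Varj\'u, {\em Expansion in perfect groups}, Geom. Funct. Anal. {\bf 22} (2012), 1832--1891.

\bibitem{Sc} P. Scott, {\em Subgroups of surface groups are almost geometric}, J. London Math. Soc. {\bf 17} (1978), 555--565.

\bibitem{St} R. Steinberg, {\em Generators for simple groups}, Canad. J. Math. {\bf 14} (1962), 277--283.

\bibitem{Ta} D. E. Taylor, {\em The Geometry of the Classical Groups}, Heldermann (1992).

\bibitem{Wi} D. T. Wise, {\em The Structure of Groups with a Quasiconvex Hierarchy}, Ann. of Math. Studies {\bf 209}, Princeton University Press (2021).

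\end{thebibliography}

\end{document}
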